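\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\rad}[1]{\big|#1\big|_{\rm Rad}}
\newcommand{\tn}[1]{\big|\!\big|\!\big|#1\big|\!\big|\!\big|}

\begin{document}

\title[Two-parameter martingales in UMD spaces]
{Burkholder--Davis--Gundy inequalities for two-parameter martingales in UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f=(f_{ij})$ be a martingale with respect to two commuting filtrations, with values in a Banach space $X$ and with differences $d_{ij}$. We prove that if $X$ is a UMD space, then
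$$\E\sup_{i,j}\|f_{ij}\|\eqsim \E\Big\|\sum_{i,j}r_i\tilde r_j\,d_{ij}\Big\|,$$
where $(r_i)$ and $(\tilde r_j)$ are independent Rademacher sequences. No regularity of the filtrations is assumed, and the UMD property is necessary. For continuous martingales the estimate extends to all moments $0<p<\infty$. This gives an It\^o isomorphism for the Brownian sheet in every UMD space and for every $0<p<\infty$.
\end{abstract}

\keywords{Two-parameter martingales, Davis inequality, UMD spaces, Stein inequality, Brownian sheet, $\gamma$-radonifying operators}
\subjclass[2020]{Primary: 60G48; Secondary: 46B09, 60G42, 60H05}
\maketitle

\section{Introduction}

By a theorem of Davis \cite{Da}, the maximal function $f^*$ and the square function $Sf$ of a real-valued martingale satisfy
\begin{equation}\label{eq:BDG}
\E (f^*)^p\eqsim \E (Sf)^p
\end{equation}
at the endpoint $p=1$. For continuous martingales the same is true for all $p>0$ by the work of Burkholder and Gundy \cite{BG}. Both facts extend to martingales with values in a UMD Banach space once $Sf$ is interpreted as a random sum, and in this form they are the basis of stochastic integration in such spaces \cite{CV,NVW,Ya}.

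In this paper we prove \eqref{eq:BDG} for UMD-valued martingales with two parameters, assuming only the commutation condition (F4) of Cairoli and Walsh \cite{CW}. For $p>1$ one can simply iterate the one-parameter result, as was done for scalars by M\'etraux \cite{Me}. For $p\le1$ iteration fails, and there is no first time at which a two-parameter martingale leaves a ball.

Our substitute for stopping is Proposition \ref{prop:local}. Given an exceptional event, we stop each column of the martingale at a random time, drawn from the quadratic variation of the conditional probability of that event. The laws of these times have a common integrable majorant, which reduces the estimate to the one-parameter theory along the rows. The columns which are not stopped in time are absorbed by means of the vector-valued Stein inequality. Jumps are handled by a two-parameter Davis decomposition, Proposition \ref{prop:davis}, which is valid in every Banach space.

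The main result, Theorem \ref{thm:davis}, states that the two-parameter Davis inequality holds in a Banach space if and only if the space is UMD. Theorem \ref{thm:cont} covers all exponents $0<p<\infty$ for continuous martingales, and Theorem \ref{thm:sheet} is the resulting It\^o isomorphism for the Brownian sheet. Neither a lattice structure nor Pisier's property $(\alpha)$ is needed, so the results apply for instance to the reflexive Schatten classes.

For real-valued martingales and $p\le 1$, the two-parameter form of \eqref{eq:BDG} was proved by Brossard \cite{Br80} for regular filtrations, and by Brossard and Chevalier \cite{BC} and Chevalier \cite{Ch} for filtrations of Brownian type. The analogue for biharmonic functions is due to Gundy and Stein \cite{GS}. See also \cite{Br81,FI} for strong martingales, \cite{Nu84,Nu85} for continuous martingales, and the monograph \cite{We}. More recently Rey \cite{Rey} obtained a martingale version of Merryfield's $L^2$-inequality \cite{Mer}. Under (F4) alone, the scalar case $p=1$ is stated as a conjecture by Rzeszut \cite{Rz}, who proves the inequality $\E f^*\lesssim\E Sf$. Theorem \ref{thm:davis} gives both inequalities, in the largest possible class of Banach spaces.

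\section{Preliminaries}

We first collect the one-parameter facts that will be used. Our general reference is \cite{HNVW}. All $\sigma$-algebras contain the null sets, and relations between random variables or events are understood almost surely. The constants in $\lesssim$ and $\eqsim$ depend only on the Banach space and the exponents.

Let $(r_i)$ and $(\tilde r_j)$ be independent Rademacher sequences on an auxiliary probability space $\Om'$, with expectation $\E'$. For a finite sequence $(x_i)$ in a real Banach space $X$ and a finite sequence $(h_i)$ in $L^q(\Om;X)$ we put
$$\rad{(x_i)}:=\Big(\E'\Big\|\sum_i r_ix_i\Big\|^2\Big)^{1/2},
\qquad \tn{(h_i)}_q:=\Big\|\,\rad{(h_i)}\Big\|_{L^q(\Om)}.$$
By the contraction principle, $\rad{(a_ix_i)}\le\rad{(b_ix_i)}$ for real numbers with $|a_i|\le|b_i|$. We shall apply this pointwise on $\Om$.

The space $X$ is a {\em UMD space} if for some (equivalently, all) $1<q<\infty$ we have
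\begin{equation}\label{eq:UMD}
\Big\|\sum_i d_i\Big\|_q\eqsim\tn{(d_i)}_q
\end{equation}
for all finite martingale difference sequences in $L^q(\Om;X)$. Such a space has nontrivial type and finite cotype, and $L^q(S;X)$ is again UMD for $1<q<\infty$.

\begin{prop}[Stein inequality]\label{prop:stein}
Let $X$ be a UMD space, let $1<q<\infty$, and let $\sigma_i$ be stopping times of a filtration $(\G_j)_{j=0}^n$. Then
$$\tn{(\E(h_i|\G_{\sigma_i}))}_q\lesssim\tn{(h_i)}_q.$$
\end{prop}

\begin{proof}
For constant times this is due to Bourgain \cite{Bo}. Apply that case to the doubly indexed family $(\one_{\{\sigma_i=j\}}h_i)_{i,j}$ and the operators $\E(\cdot|\G_j)$. At each point of $\Om$ and for each $i$, only the term $j=\sigma_i$ contributes to either side.
\end{proof}

The next result is the extrapolation theorem for operator-valued martingale transforms; see \cite{MT} and \cite[Section 3.5]{HNVW}. A star denotes the maximum of the norm over all indices.

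\begin{prop}\label{prop:extra}
Let $v_1,v_2,\dots$ be contractions on a Banach space $Y$. For a finite $Y$-valued martingale $g$ with $g_0=0$ put $(v\cdot g)_j:=\sum_{l\le j}v_l(g_l-g_{l-1})$. If $\|(v\cdot g)^*\|_{p_0}\le C\|g^*\|_{p_0}$ for some $p_0\in[1,\infty)$ and all such $g$, then the same holds for every $p\in[1,\infty)$, with a constant depending only on $C$, $p_0$ and $p$.
\end{prop}

For real-valued $h_j$ we also need the $\ell^2$-valued and the dual Doob inequalities:
\begin{align}
\Big\|\sum_j\max_i|\E(h_j|\G_i)|^2\Big\|_s&\lesssim\Big\|\sum_j|h_j|^2\Big\|_s,
&&1\le s<\infty,\label{eq:FS}\\
\Big\|\sum_j\E(|h_j|\,|\G_{j-1})\Big\|_s&\lesssim\Big\|\sum_j|h_j|\Big\|_s,
&&1\le s<\infty.\label{eq:dualDoob}
\end{align}

We now turn to two parameters. Let $(\F^1_i)_{i=0}^n$ and $(\F^2_j)_{j=0}^n$ be filtrations whose conditional expectations $\E^1_i$ and $\E^2_j$ commute. This is condition (F4). The product $\E_{ij}:=\E^1_i\E^2_j$ is the conditional expectation onto $\F_{ij}:=\F^1_i\cap\F^2_j$. We write $\Delta^k_i:=\E^k_i-\E^k_{i-1}$.

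A {\em two-parameter martingale} is a family $f_{ij}=\E_{ij}f_{nn}$, which we identify with $f=f_{nn}$. We always assume that $f_{i0}=f_{0j}=0$, since the boundary terms are covered by the one-parameter theory. Then $f=\sum_{i,j=1}^nd_{ij}$ with $d_{ij}:=\Delta^1_i\Delta^2_jf$, and we define
$$f^*:=\max_{i,j}\|f_{ij}\|,\qquad
Sf:=\Big(\E'\Big\|\sum_{i,j}r_i\tilde r_j\,d_{ij}\Big\|^2\Big)^{1/2}.$$
In a Hilbert space, $(Sf)^2=\sum\|d_{ij}\|^2$. If $X$ is UMD, two applications of Doob's inequality and of \eqref{eq:UMD} give
\begin{equation}\label{eq:Lq}
\|f^*\|_q\eqsim\|f\|_q\eqsim\|Sf\|_q,\qquad 1<q<\infty.
\end{equation}

The two halves of \eqref{eq:BDG} will be proved at the same time. Put $Y:=L^2(\Om';X)$ and regard $X$ as the subspace of constant functions. For a $Y$-valued two-parameter martingale let
$$Tf:=\sum_{i,j}r_i\tilde r_j\,d_{ij}.$$
By the contraction principle, $\|(Tf)_{ij}\|_Y$ is nondecreasing in $i$ and $j$ when $f$ is $X$-valued. Hence
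\begin{equation}\label{eq:T}
T(Tf)=f\ \text{ for all } f,\qquad (Tf)^*=Sf\ \text{ for $X$-valued } f.
\end{equation}
We have $T=T_1T_2$ with $T_1:=\sum_ir_i\Delta^1_i$ and $T_2:=\sum_j\tilde r_j\Delta^2_j$. If $X$ is UMD, these transforms are bounded on $L^2(\Om;Y)$ by Fubini's theorem. By Proposition \ref{prop:extra} and Doob's inequality it follows that
\begin{equation}\label{eq:Tq}
\|(Tf)^*\|_q\lesssim\|f\|_q\quad(1<q<\infty),\qquad \E(T_kg)^*\lesssim\E g^*.
\end{equation}
In the second estimate $g$ is a one-parameter $Y$-valued $\F^k$-martingale starting at zero.

\begin{rem}
Apart from the one-parameter inequalities, the UMD property enters through the Stein inequality and nontrivial type in Lemma \ref{lem:small}, and through finite cotype in Theorem \ref{thm:cont}. It is not used in Section \ref{sec:dec}.
\end{rem}

\section{The local estimate}

Throughout this section $X$ is a UMD space. We start with a lemma which provides a small constant in the Stein inequality.

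\begin{lem}\label{lem:small}
Let $1<q<\infty$. There is $\delta>0$, depending only on $q$ and $X$, with the following property. For each $i$ let $\sigma_i^0\le\dots\le\sigma_i^m$ be stopping times of a filtration $(\G_j)_{j=0}^n$, and let $B_i^0\supseteq\dots\supseteq B_i^m$ be events such that
$$B_i^l\in\G_{\sigma_i^l},\qquad \P(B_i^{l+1}|\G_{\sigma_i^l})\le\tfrac12\qquad(0\le l<m).$$
If $h_i\in L^q(\Om;X)$ vanishes outside $B_i^m$, then
$$\tn{(\E(h_i|\G_{\sigma_i^0}))}_q\lesssim m^{-\delta}\tn{(h_i)}_q.$$
\end{lem}

\begin{proof}
For $0\le l<m$ put $D_i^l:=B_i^l\setminus B_i^{l+1}$ and
$$h_i^l:=\frac{\one_{D_i^l}}{\P(D_i^l|\G_{\sigma_i^l})}\,\E(h_i|\G_{\sigma_i^l}).$$
The denominator is at least $\frac12$ on $B_i^l$, and the last factor vanishes outside $B_i^l$. Hence $h_i^l$ and $h_i$ have the same conditional expectation given $\G_{\sigma_i^l}$, and therefore given $\G_{\sigma_i^0}$. By the contraction principle and Proposition \ref{prop:stein}, $\tn{(h_i^l)_i}_q\lesssim\tn{(h_i)}_q$.

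For fixed $i$ the functions $h_i^l$ have disjoint supports. Thus $\tn{(\sum_l\theta_lh_i^l)_i}_q$ does not depend on the signs $\theta_l=\pm1$. The space $L^q(\Om;Y)$ has some type $p_0>1$. Using Proposition \ref{prop:stein} once more and averaging over the signs, we obtain
$$m\,\tn{(\E(h_i|\G_{\sigma_i^0}))}_q
\lesssim\tn{\big(\textstyle\sum_lh_i^l\big)_i}_q\lesssim m^{1/p_0}\tn{(h_i)}_q.$$
So we may take $\delta=1-1/p_0$.
\end{proof}

The use of the martingale $\E_{ij}\one_A$ to localize away from an event $A$ goes back to the scalar theory \cite{Br80,GS,Mer,Rey}, where it is combined with $L^2$-identities. The next proposition takes the place of these identities.

\begin{prop}\label{prop:local}
Let $1<q<r<\infty$, let $f\in L^r(\Om;X)$ be a two-parameter martingale, let $A$ be an event, and put $u_{ij}:=\E_{ij}\one_A$. Suppose that $0\le K\in L^r(\Om)$ satisfies
$$\|f_{ij}\|\le K\ \text{ on }\ \Gamma_{ij}:=\{u_{i-1,j-1}<1\},\qquad 1\le i,j\le n.$$
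Then there is a two-parameter martingale $\hat f$ such that $\hat f_{ij}=f_{ij}$ on $\{u^*\le\frac12\}$ for all $i,j$, and
$$\|\hat f\|_q\lesssim\Theta:=\|K\|_q+\P(A)^{\frac1q-\frac1r}\|K\|_r.$$
\end{prop}

\begin{proof}
Write $\G_j:=\F^2_j$. For $1\le i\le n$, both
$$g^i_j:=f_{ij}-f_{i-1,j}\qquad\text{and}\qquad v^i_j:=u_{i-1,j}$$
are $(\G_j)$-martingales, and $g^i_0=0$. For $\frac12\le a<1$ define
\begin{gather*}
\tau_i(a):=\min\{j\ge0:\ v^i_j>a\}\wedge n,\qquad G_i:=\{v^i_0\le\tfrac12\},\\
N(a):=\tn{(\one_{G_i}g^i_{\tau_i(a)})}_q.
\end{gather*}
The function $N$ is bounded by $\sum_{i,j}\|g^i_j\|_q<\infty$. Since $\{j\le\tau_i(\frac12)\}\in\F_{i-1,j-1}$, the formula
$$\hat f:=\sum_{i,j}\one_{\{j\le\tau_i(1/2)\}}d_{ij}=\sum_i\one_{G_i}g^i_{\tau_i(1/2)}$$
defines a two-parameter martingale whose differences are the terms of the first sum. It agrees with $f$ on $\{u^*\le\frac12\}$. The terms of the second sum are its $\F^1$-martingale differences, so $\|\hat f\|_q\lesssim N(\frac12)$ by \eqref{eq:UMD}.

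We shall prove that, with $C$ depending only on $q$, $r$ and $X$,
\begin{equation}\label{eq:iter}
N(a)\le\tfrac18N(b)+C(b-a)^{-2}\Theta,\qquad\tfrac12\le a<b<1.
\end{equation}
Iterating this along the points $1-2^{-k}$, $k\ge1$, and using that $N$ is bounded, we get $N(\frac12)\le C\Theta\sum_{k\ge1}8^{1-k}4^{k+1}$. This proves the proposition.

\smallskip
{\em Step 1: Randomized stopping.}
Fix $a<b$ and an integer $m\ge1$, to be chosen later. Put
$$\eta:=\Big(\frac{b-a}{3m}\Big)^2,\qquad a_l:=a+3l\sqrt\eta,\qquad
\sigma_i^l:=\tau_i(a_l)\qquad(0\le l\le m).$$
We drop the index $i$ when it is fixed. On $G$ we have $1\le\sigma^0\le\dots\le\sigma^m$. With $\Delta v_j:=v_j-v_{j-1}$, let
$$c_j:=(\Delta v_j)^2+\E^2_{j-1}(\Delta v_j)^2,\qquad
C_j:=\one_G\sum_{\sigma^0\le k\le j\wedge\sigma^m}c_k,$$
and
$$\mu_j:=\frac{C_j\wedge\eta-C_{j-1}\wedge\eta}{\eta},\qquad
\nu:=\one_G-\sum_{j=1}^n\mu_j=\one_G\Big(1-\frac{C_n}\eta\Big)_+.$$
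The variable $\mu_j$ is $\G_j$-measurable and vanishes unless $\sigma^0\le j\le\sigma^m$. As $j\le\sigma^m$ implies $v_{j-1}\le b<1$, we have
\begin{equation}\label{eq:mu}
0\le\mu^i_j\le\eta^{-1}\one_{\Gamma_{ij}}c^i_j.
\end{equation}

For $\Lambda\in\G_{\sigma^0}$ the variable $\one_\Lambda\mu_j$ is $\G_j$-measurable. Optional sampling therefore gives $\E(\mu_jg_{\sigma^m}|\G_{\sigma^0})=\E(\mu_jg_j|\G_{\sigma^0})$. Also, $\sigma^m=n$ on $\{v_{\sigma^m}\le b\}$. Consequently,
\begin{equation}\label{eq:three}
\one_Gg_{\sigma^0}=\E\Big(\sum_{j=1}^n\mu_jg_j
+\nu\one_{\{v_{\sigma^m}\le b\}}g_n
+\nu\one_{\{v_{\sigma^m}>b\}}g_{\sigma^m}\,\Big|\,\G_{\sigma^0}\Big).
\end{equation}

\smallskip
{\em Step 2: The first two terms.}
If $u_{i-1,j-1}=1$, then $u_{i,j-1}=1$. Thus the events $\Gamma_{ij}\in\F^1_{i-1}$ decrease in $i$. For fixed $k,j\ge1$ the sum $\sum_{i\ge k}\one_{\Gamma_{ij}}g^i_j$ therefore telescopes, and its norm is at most $2K$. Its terms are $\F^1$-martingale differences. Put
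$$Z_{kj}:=\rad{(\one_{\Gamma_{ij}}g^i_j)_{i\ge k}}.$$
Let $1<t<\infty$ and let $\alpha\ge0$ be bounded and $\F^1_{k-1}$-measurable. Applying \eqref{eq:UMD} to these differences multiplied by $\alpha^{1/t}$, we find
\begin{equation}\label{eq:row}
\E(\alpha Z_{kj}^t)\lesssim\E(\alpha K^t).
\end{equation}

The scalar factor in the second term of \eqref{eq:three} lies between $0$ and $\one_{\Gamma_{in}}$. By Proposition \ref{prop:stein} and \eqref{eq:row}, the contribution of this term to $N(a)$ is $\lesssim\|Z_{1n}\|_q\lesssim\|K\|_q$.

For the first term, put $R:=\sum_j\max_ic^i_j$. We claim that
\begin{equation}\label{eq:R}
\E R^s\lesssim\P(A),\qquad1\le s<\infty.
\end{equation}
Indeed, $\Delta v^i_j=\E^1_{i-1}\Delta^2_j\one_A$. With $\xi_j:=\max_i|\E^1_i\Delta^2_j\one_A|^2$ we thus have $R\le\sum_j(\xi_j+\E^2_{j-1}\xi_j)$. By \eqref{eq:dualDoob}, \eqref{eq:FS} and the scalar case of \eqref{eq:UMD},
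$$\|R\|_s\lesssim\Big\|\sum_j|\Delta^2_j\one_A|^2\Big\|_s\lesssim\|\one_A\|_{2s}^2,$$
which is \eqref{eq:R}.

Let $\alpha_{kj}:=\max_{i\le k}c^i_j-\max_{i<k}c^i_j$, the empty maximum being zero. By the commutation hypothesis, $\alpha_{kj}$ is $\F^1_{k-1}$-measurable. Moreover $c^i_j\le\sum_{k\le i}\alpha_{kj}$ and $\sum_{k,j}\alpha_{kj}=R$. Fix $t\in(q,r)$. From \eqref{eq:mu}, the contraction principle and H\"older's inequality we obtain the pointwise bound
$$\eta\,\rad{\big(\textstyle\sum_j\mu^i_jg^i_j\big)_i}
\le\displaystyle\sum_{k,j}\alpha_{kj}Z_{kj}
\le R^{1-\frac1t}\Big(\sum_{k,j}\alpha_{kj}Z_{kj}^t\Big)^{\frac1t}.$$
Let $\frac1w=\frac1q-\frac1t$, and note that $w(1-\frac1t)\ge1$. By \eqref{eq:row} and \eqref{eq:R}, the $L^q$-norm of the right-hand side is at most a constant times
$$\|R^{1-\frac1t}\|_w\,\big(\E(RK^t)\big)^{\frac1t}
\lesssim\P(A)^{\frac1q-\frac1t}\,\P(A)^{\frac1t-\frac1r}\|K\|_r.$$
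By Proposition \ref{prop:stein}, the contribution of the first term to $N(a)$ is $\lesssim\eta^{-1}\Theta$.

\smallskip
{\em Step 3: The third term.}
For $0\le l\le m$ put
$$B^l:=G\cap\{v_{\sigma^l}>a_l\}\cap\{C_{\sigma^l}<\eta\}\in\G_{\sigma^l}.$$
These events decrease in $l$, and the third term in \eqref{eq:three} vanishes outside $B^m$. For $l<m$ consider
$$\zeta:=\sum_{\sigma^l<j\le\sigma^{l+1}}
\one_{\{\sum_{\sigma^l<k\le j}\E^2_{k-1}(\Delta v_k)^2\le\eta\}}\,\Delta v_j.$$
The multipliers are predictable, so $\E(\zeta^2|\G_{\sigma^l})\le\eta$. On $B^{l+1}$ all the indicators equal one. There we also have $v_{\sigma^l-1}\le a_l$ and $(\Delta v_{\sigma^l})^2\le C_{\sigma^l}<\eta$, so that
$$\zeta=v_{\sigma^{l+1}}-v_{\sigma^l}>a_{l+1}-a_l-\sqrt\eta=2\sqrt\eta.$$
Chebyshev's inequality gives $\P(B^{l+1}|\G_{\sigma^l})\le\frac14$. By Lemma \ref{lem:small} and $0\le\nu\le\one_G$, the contribution of the third term to $N(a)$ is at most $C'm^{-\delta}N(b)$, where $C'$ depends only on $q$ and $X$. Choosing $m$ with $C'm^{-\delta}\le\frac18$, we arrive at \eqref{eq:iter}.
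\end{proof}

Moment estimates now follow through a distribution inequality of the kind introduced by Fefferman and Stein \cite{FS}.

\begin{cor}\label{cor:pred}
Let $0<p\le1$ and let $f\in L^2(\Om;Y)$ be a two-parameter martingale such that
$$\|f_{ij}\|\le\lambda_{ij}+J,\qquad1\le i,j\le n,$$
where $\lambda_{ij}\ge0$ is $\F_{i-1,j-1}$-measurable and $0\le J\in L^2(\Om)$. Then
$$\|(Tf)^*\|_p\lesssim\|\lambda^*\|_p+\|J\|_2.$$
\end{cor}

\begin{proof}
Let $s>\|J\|_2$ and $A:=\{\lambda^*>s\}$. The event $\{\lambda_{ij}>s\}$ is an $\F_{i-1,j-1}$-measurable subset of $A$, so $u_{i-1,j-1}=1$ on it. Proposition \ref{prop:local} thus applies in the UMD space $Y$, with $K=\lambda^*\wedge s+J$, $q=\frac32$ and $r=2$.

On $\{u^*\le\frac12\}$ we have $(Tf)^*=(T\hat f)^*$, and $\P(u^*>\frac12)\le64\,\P(A)$ by Doob's $L^2$-inequality in each variable. By \eqref{eq:Tq} and Young's inequality,
\begin{align*}
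\P((Tf)^*>s)&\lesssim\P(A)+s^{-q}\E K^q+\P(A)^{1-\frac q2}(s^{-2}\E K^2)^{\frac q2}\\
&\lesssim s^{-q}\,\E(\lambda^*\wedge s)^q+s^{-q}\|J\|_2^q.
\end{align*}
Multiply by $ps^{p-1}$ and integrate over $s>\|J\|_2$, using $p<q$. The remaining values of $s$ contribute at most $\|J\|_2^p$.
\end{proof}

\section{A Davis decomposition}\label{sec:dec}

In this section martingales take values in an arbitrary Banach space. We show that a two-parameter martingale has a predictable majorant up to two error terms, which are sums of one-parameter martingales. A decomposition of this shape for the scalar square function norm is due to Rzeszut \cite{Rz}. Here we work with the maximal norm.

We begin with a one-parameter lemma. Its proof combines the compensation of large jumps from \cite{Da} with the usual splitting into dyadic levels.

\begin{lem}\label{lem:split}
Let $g$ be a martingale for $(\G_j)_{j=0}^n$ with $g_0=0$. Let $u,w,x,y$ be bounded nonnegative adapted sequences, with $u$ and $w$ nondecreasing, such that
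$$\|g_j\|\le u_{j-1}+w_{j-1}+x_j+y_j,\qquad1\le j\le n.$$
Put $\bar x_j:=\sum_{l=1}^j(x_l+\E(x_l|\G_{l-1}))$, and define $\bar y_j$ in the same way. Then $g=a+b$, where $a$ and $b$ are martingales starting at zero and
$$\|a_j\|\le81(u_{j-1}+\bar x_j),\qquad\|b_j\|\le81(w_{j-1}+\bar y_j).$$
\end{lem}

\begin{proof}
Put $m_j:=\|g_{j-1}\|+u_{j-1}+w_{j-1}$, so that $\|g_j-g_{j-1}\|\le m_j+x_j+y_j$. Split $g_j-g_{j-1}$ into three parts in the proportion $m_j:x_j:y_j$, and subtract from each part its conditional expectation given $\G_{j-1}$. This gives a decomposition into martingales $g=h+a'+b'$ with
$$\|h_j-h_{j-1}\|\le2m_j,\qquad\|a'_j\|\le\bar x_j,\qquad\|b'_j\|\le\bar y_j.$$
Hence
$$\|h_j\|\le\|g_{j-1}\|+\bar x_{j-1}+\bar y_{j-1}+2m_j\le U_j+W_j,$$
where $U_j:=5(u_{j-1}+\bar x_{j-1})$ and $W_j:=5(w_{j-1}+\bar y_{j-1})$ are predictable and nondecreasing.

For $k\in\mathbb Z$, the indices $j$ with $2^{k-1}<U_j+W_j\le2^k$ form an interval. The increment of $h$ over any subinterval of it has norm at most $2^{k+1}$. Say that this interval is of the first kind if $U_j\ge W_j$ at its first point, and of the second kind otherwise. The event that $j$ lies in an interval of a given kind belongs to $\G_{j-1}$. Summing the differences of $h$ over the intervals of each kind therefore gives martingales $a''$ and $b''$ with $h=a''+b''$.

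If $k$ labels the last interval of the first kind which has started by time $j$, then $U_j>2^{k-2}$, and so
$$\|a''_j\|\le\sum_{l\le k}2^{l+1}\le16U_j.$$
Similarly $\|b''_j\|\le16W_j$. Take $a=a'+a''$ and $b=b'+b''$.
\end{proof}

\begin{prop}\label{prop:davis}
Every bounded two-parameter martingale $f$ is a sum $f=e+b+c$ of bounded two-parameter martingales such that $\|e_{ij}\|\le\lambda_{ij}$ for certain $\F_{i-1,j-1}$-measurable $\lambda_{ij}$, and
$$\E\lambda^*+\sum_i\E\max_j\|b_{ij}-b_{i-1,j}\|
+\sum_j\E\max_i\|c_{ij}-c_{i,j-1}\|\le C\,\E f^*.$$
The constant $C$ is absolute.
\end{prop}

\begin{proof}
For $V\in L^2(\Om)$, Doob's inequality and orthogonality show that each of
\begin{equation}\label{eq:four}
\begin{gathered}
\E\max_{i,j}|\E_{ij}V|^2,\qquad\sum_{i,j}\E|\Delta^1_i\Delta^2_jV|^2,\\
\sum_i\E\max_j|\E^2_j\Delta^1_iV|^2,\qquad\sum_j\E\max_i|\E^1_i\Delta^2_jV|^2
\end{gathered}
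\end{equation}
is at most $16\,\E V^2$.

\smallskip
{\em Step 1: Predictability in the first variable.}
Take $V:=(f^*)^{1/2}$ and $g^i_j:=f_{ij}-f_{i-1,j}$. Both $\|f_{ij}\|^{1/2}$ and $\|f_{i-1,j}\|^{1/2}$ are $\F_{ij}$-measurable and bounded by $V$. Hence $\|g^i_j\|\le2|\E_{ij}V|^2$. Since
$$\E_{ij}=\E_{i-1,j-1}+\E^2_{j-1}\Delta^1_i+\E^1_{i-1}\Delta^2_j+\Delta^1_i\Delta^2_j,$$
Lemma \ref{lem:split} applies to $g^i$ and the filtration $(\F_{ij})_j$, with
\begin{align*}
u^i_j&:=8\max_{l\le j}|\E_{i-1,l}V|^2,& x^i_j&:=8|\E^1_{i-1}\Delta^2_jV|^2,\\
w^i_j&:=8\max_{l\le j}|\E^2_l\Delta^1_iV|^2,& y^i_j&:=8|\Delta^1_i\Delta^2_jV|^2.
\end{align*}
Let $g^i=a^i+b^i$ be the resulting decomposition. On $\F^1_i$-measurable functions, conditioning on $\F_{ij}$ is the same as applying $\E^2_j$. It follows that $a^i$ and $b^i$ are $\F^2$-martingales, and that $u^i_{j-1}+\bar x^i_j$ is $\F_{i-1,j}$-measurable. By \eqref{eq:four},
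\begin{gather*}
\E\max_i(u^i_n+\bar x^i_n)\le\E\max_iu^i_n+2\sum_j\E\max_ix^i_j\lesssim\E f^*,\\
\sum_i\E\max_j\|b^i_j\|\lesssim\sum_i\E(w^i_n+\bar y^i_n)\lesssim\E f^*.
\end{gather*}

Now replace $a^i$ and $b^i$ by their images under $I-\E^1_{i-1}$. They remain $\F^2$-martingales with sum $g^i$. The pointwise bound on $a^i$ and the bound on $\E\max_j\|b^i_j\|$ are at most doubled. The sums
$$a_{ij}:=\sum_{k\le i}a^k_j,\qquad b_{ij}:=\sum_{k\le i}b^k_j$$
are then two-parameter martingales with $f=a+b$, and $b$ satisfies the required estimate. In particular $\E a^*\le\E f^*+\E b^*\lesssim\E f^*$. Put $\ell_{i0}:=0$ and
$$\ell_{ij}:=\|a_{i-1,j}\|+162(u^i_{j-1}+\bar x^i_j),\qquad i,j\ge1.$$
Then $\ell_{ij}$ is $\F_{i-1,j}$-measurable, $\|a_{ij}\|\le\ell_{ij}$, and $\E\ell^*\lesssim\E f^*$.

\smallskip
{\em Step 2: Predictability in both variables.}
This time take $V:=(\ell^*)^{1/2}$, and put $h^j_i:=a_{ij}-a_{i,j-1}$. Then
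$$\|h^j_i\|\le\ell_{ij}+\ell_{i,j-1}\le2|\E_{i-1,j}V|^2\le\tilde u^j_{i-1}+\tilde w^j_{i-1},$$
where
$$\tilde u^j_i:=4\max_{l\le i}|\E_{l,j-1}V|^2,\qquad
\tilde w^j_i:=4\max_{l\le i}|\E^1_l\Delta^2_jV|^2.$$
Apply Lemma \ref{lem:split}, with $x=y=0$, to $h^j$ and the filtration $(\F_{ij})_i$. Then apply $I-\E^2_{j-1}$ to both parts. We obtain $\F^1$-martingales with $h^j=e^j+c^j$ and
$$\|e^j_i\|\le162\,\tilde u^j_{i-1},\qquad
\|c^j_i\|\le\beta_{ij}:=81(\tilde w^j_{i-1}+\E^2_{j-1}\tilde w^j_{i-1}).$$
Here $\beta_{ij}$ is $\F_{i-1,j}$-measurable, and $\sum_j\E\max_i\beta_{ij}\lesssim\E f^*$ by \eqref{eq:four}.

The sums $e_{ij}:=\sum_{l\le j}e^l_i$ and $c_{ij}:=\sum_{l\le j}c^l_i$ are two-parameter martingales with $a=e+c$, and $c$ satisfies the required estimate. Finally, from $e_{ij}=a_{i,j-1}-c_{i,j-1}+e^j_i$ we get
$$\|e_{ij}\|\le\lambda_{ij}:=\ell_{i,j-1}+\sum_{l<j}\beta_{il}+162\,\tilde u^j_{i-1}.$$
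This variable is $\F_{i-1,j-1}$-measurable, and $\E\lambda^*\lesssim\E f^*$.
\end{proof}

\section{The Davis inequality}

We can now combine the results of the last two sections.

\begin{thm}[Two-parameter Davis inequality]\label{thm:davis}
Let $X$ be a UMD space. For every pair of commuting filtrations and every $X$-valued two-parameter martingale $f$ we have
$$\E f^*\eqsim\E Sf,$$
with constants depending only on $X$. Conversely, a Banach space with this property is a UMD space.
\end{thm}

\begin{proof}
By \eqref{eq:T} it suffices to prove that
\begin{equation}\label{eq:TH1}
\E(Tf)^*\lesssim\E f^*
\end{equation}
for all $Y$-valued two-parameter martingales, since this can be applied to both $f$ and $Tf$. For fixed $n$ both sides are continuous on $L^1(\Om;Y)$, so we may assume that $f$ is bounded.

Let $f=e+b+c$ as in Proposition \ref{prop:davis}. Corollary \ref{cor:pred}, with $p=1$ and $J=0$, gives $\E(Te)^*\lesssim\E\lambda^*\lesssim\E f^*$. With $b^i_j:=b_{ij}-b_{i-1,j}$ we have $(Tb)_{ij}=\sum_{k\le i}r_k(T_2b^k)_j$. Hence, by \eqref{eq:Tq},
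$$\E(Tb)^*\le\sum_k\E(T_2b^k)^*\lesssim\sum_k\E\max_j\|b^k_j\|\lesssim\E f^*.$$
The martingale $c$ is treated symmetrically. This proves \eqref{eq:TH1}.

For the converse, let $g$ be an $X$-valued martingale for $(\G_i)_{i=0}^n$ with $g_0=0$, and let $\varepsilon$ be an independent random sign. Take $\F^1_i:=\sigma(\G_i,\varepsilon)$, $\F^2_0:=\G_n$, and $\F^2_j:=\sigma(\G_n,\varepsilon)$ for $j\ge1$. These filtrations commute. For $f:=\varepsilon g_n$ the hypothesis reads
$$\E g^*\eqsim\E\rad{(g_i-g_{i-1})}.$$
The right-hand side is invariant under changes of sign of the differences. Proposition \ref{prop:extra} now shows that $X$ is a UMD space.
\end{proof}

\begin{rem}
The constants do not depend on $n$, so the theorem extends to martingales indexed by $\mathbb N^2$ by monotone convergence. If $X$ is a UMD Banach lattice, the Khintchine--Maurey inequalities allow one to replace $Sf$ by $\|(\sum_{i,j}|d_{ij}|^2)^{1/2}\|_X$.
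\end{rem}

\section{Extension to $0<p<1$}

For $p<1$ the equivalence \eqref{eq:BDG} already fails for general real-valued martingales with one parameter. We show that continuity of the martingale is enough to restore it. The filtrations may still carry discontinuous martingales.

Let $(\F^1_s)_{s\in[0,1]}$ and $(\F^2_t)_{t\in[0,1]}$ be commuting filtrations, and let $M_{st}=\E^1_s\E^2_tM_{11}$ be a martingale with continuous paths which vanishes on the axes. Put $M^*:=\sup_{s,t}\|M_{st}\|$. For a partition $\pi$ of $[0,1]$ with mesh $|\pi|$, let $M^\pi$ denote the restriction of $M$ to $\pi\times\pi$.

\begin{thm}[Burkholder--Davis--Gundy inequalities, continuous version]\label{thm:cont}
Let $X$ be a UMD space and let $0<p<\infty$. There is a constant $C$, depending only on $p$ and $X$, such that for all $M$ as above with $M_{11}\in L^{p\vee2}(\Om;X)$,
$$C^{-1}\limsup_{|\pi|\to0}\E(SM^\pi)^p\le\E(M^*)^p\le C\liminf_{|\pi|\to0}\E(SM^\pi)^p.$$
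\end{thm}

\begin{proof}
By continuity and dominated convergence, $\E((M^\pi)^*)^p\to\E(M^*)^p$. In view of \eqref{eq:Lq} we may therefore assume that $p\le1$.

Put $f:=M^\pi$. For a two-parameter martingale $h$ let $J(h):=\max_{i,j}\|h_{ij}-h_{i-1,j-1}\|$. We apply Corollary \ref{cor:pred} to $h=f$ and to $h=Tf$, with $\lambda_{ij}=\|h_{i-1,j-1}\|$. By \eqref{eq:T} this gives
$$\|Sf\|_p\lesssim\|f^*\|_p+\|J(f)\|_2,\qquad
\|f^*\|_p\lesssim\|Sf\|_p+\|J(Tf)\|_2.$$
It remains to show that both error terms tend to zero with $|\pi|$. Since $h_{ij}-h_{i-1,j-1}=\E^2_j\Delta^1_ih+\E^1_{i-1}\Delta^2_jh$, Doob's inequality gives
$$\|J(h)\|_2\le2\sum_{k=1}^2\big\|\max_i\|\Delta^k_ih\|\,\big\|_2.$$
By symmetry we need only consider $k=1$. The variables $\Delta^1_if$ are the increments of the continuous martingale $s\mapsto M_{s1}$, so that
$$\varepsilon_\pi:=\big\|\max_i\|\Delta^1_if\|\,\big\|_2\to0.$$
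This settles the case $h=f$.

For $h=Tf$, let $X$ have cotype $q_0<\infty$ and put $Q:=2q_0$. We have
$$\max_i\|\Delta^1_iTf\|_Y=\max_i\rad{(d_{ij})_j}
\le\Big(\E'\Big\|\sum_j\tilde r_j\,(d_{ij})_i\Big\|_{\ell^Q(X)}^2\Big)^{1/2}.$$
The space $\ell^Q(X)$ is UMD, and $\sum_jd_{ij}=\Delta^1_if$. By \eqref{eq:UMD}, the $L^2$-norm of the right-hand side is therefore at most a constant times
$$\|(\Delta^1_if)_i\|_{L^2(\Om;\ell^Q(X))}
\le\varepsilon_\pi^{1/2}\,\|(\Delta^1_if)_i\|_{L^2(\Om;\ell^{q_0}(X))}^{1/2}
\lesssim\varepsilon_\pi^{1/2}\|M_{11}\|_2^{1/2}.$$
In the last step we used cotype $q_0$ and \eqref{eq:UMD}. This bound tends to zero.
\end{proof}

For real-valued $M$ and filtrations satisfying the usual conditions, Nualart \cite{Nu84} proved that $(SM^\pi)^2$ converges in $L^1$ to the quadratic variation $[M]_{11}$ along refining partitions with mesh tending to zero. In that case Theorem \ref{thm:cont} takes the following form.

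\begin{cor}
For continuous square integrable real-valued two-parameter martingales which vanish on the axes,
$$\E(M^*)^p\eqsim\E[M]_{11}^{p/2},\qquad0<p\le1,$$
with constants depending only on $p$.
\end{cor}

\section{The It\^o isomorphism for the Brownian sheet}

Let $W$ be an isonormal Gaussian process on $H:=L^2((0,1)^2)$. Let $\F^1_s$ and $\F^2_t$ be generated by the variables $W(h)$ with $h$ supported in $(0,s)\times(0,1)$ and $(0,1)\times(0,t)$, respectively. These filtrations commute. By a theorem of Wong and Zakai \cite{WZ} (see also \cite{CW}), every square integrable real-valued martingale which vanishes on the axes is the sum of two stochastic integrals. We recall their definition for elementary integrands.

Let $0=t_0<\dots<t_m=1$, $I_a:=(t_{a-1},t_a]$, and $h_{ab}:=\one_{I_a\times I_b}$. An {\em elementary pair} $(\phi,\psi)$ is given by
$$\phi=\sum_{a,b}h_{ab}\ot\phi_{ab},\qquad
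\psi=\sum_{a'<a,\ b'<b}h_{ab'}\ot h_{a'b}\ot\psi_{aba'b'},$$
where $\phi_{ab}$ and $\psi_{aba'b'}$ are simple $X$-valued random variables, measurable with respect to $\F^1_{t_{a-1}}\cap\F^2_{t_{b-1}}$. With $\chi_{st}:=\one_{(0,s]\times(0,t]}$, its integral is the continuous martingale
$$I(\phi,\psi)_{st}:=\sum W(\chi_{st}h_{ab})\phi_{ab}
+\sum W(\chi_{st}h_{ab'})W(\chi_{st}h_{a'b})\psi_{aba'b'}.$$

Let $W^0,W^1,W^2$ be independent copies of $W$ on another probability space, with expectation $\widetilde\E$. The $\gamma$-radonifying norms of $\phi$ and $\psi$ are the random variables defined by
\begin{align*}
\|\phi\|_{\gamma(H,X)}^2&=\widetilde\E\Big\|\sum W^0(h_{ab})\phi_{ab}\Big\|^2,\\
\|\psi\|_{\gamma(H,\gamma(H,X))}^2&=\widetilde\E\Big\|\sum W^1(h_{ab'})W^2(h_{a'b})\psi_{aba'b'}\Big\|^2.
\end{align*}

\begin{thm}[It\^o isomorphism]\label{thm:sheet}
Let $X$ be a UMD space and let $0<p<\infty$. For all elementary pairs,
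$$\E\sup_{s,t}\|I(\phi,\psi)_{st}\|^p\eqsim
\E\|\phi\|_{\gamma(H,X)}^p+\E\|\psi\|_{\gamma(H,\gamma(H,X))}^p,$$
with constants depending only on $p$ and $X$.
\end{thm}

\begin{proof}
Put $M:=I(\phi,\psi)$. Let $\pi_n=(s_i)$ be obtained by dividing each $I_a$ into $n$ equal parts, and set
$$e_n:=\sum_ir_i\one_{(s_{i-1},s_i]},\qquad\tilde e_n:=\sum_j\tilde r_j\one_{(s_{j-1},s_j]}.$$
Let $U^0_n$, $U^1_n$, $U^2_n$ be the isometries of $H$ given by multiplication with $e_n\ot\tilde e_n$, $e_n\ot1$, $1\ot\tilde e_n$. For $a'<a$ and $b'<b$ we have
$$W(\chi_{st}h_{ab'})W(\chi_{st}h_{a'b})=W(\chi_{s1}h_{ab'})W(\chi_{1t}h_{a'b}).$$
Indeed, the factors agree if $s>t_{a-1}$ and $t>t_{b-1}$, and otherwise both products vanish. Taking rectangular increments, we find
$$TM^{\pi_n}=\sum W(U^0_nh_{ab})\phi_{ab}
+\sum W(U^1_nh_{ab'})W(U^2_nh_{a'b})\psi_{aba'b'}.$$

By Hoeffding's inequality and the Borel--Cantelli lemma, $e_n$ and $\tilde e_n$ tend to zero weakly in $L^2(0,1)$ for almost every $\omega'\in\Om'$. Fix such an $\omega'$. The three self-adjoint operators $U^k_n$ then tend to zero weakly, and the product of any two different ones is the third. Comparing covariances, we see that the finite-dimensional distributions of
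$$(W,\ W\circ U^0_n,\ W\circ U^1_n,\ W\circ U^2_n)$$
converge to those of $(W,W^0,W^1,W^2)$.

The coefficients of $\phi$ and $\psi$ can be approximated in probability by continuous functions of finitely many variables $W(h)$. Hence $TM^{\pi_n}(\omega')$ converges in distribution to
$$Z:=\sum W^0(h_{ab})\phi_{ab}+\sum W^1(h_{ab'})W^2(h_{a'b})\psi_{aba'b'}.$$
Each moment of $TM^{\pi_n}(\omega')$ is bounded uniformly in $n$ and $\omega'$, and therefore
$$\E\,\E'\|TM^{\pi_n}\|_X^p\to\E\,\widetilde\E\|Z\|^p.$$

By the Kahane--Khintchine inequalities, which also hold for double sums and for all $0<p<\infty$, the left-hand side is comparable to $\E(SM^{\pi_n})^p$. The symmetry $W^0\mapsto-W^0$ separates the two terms of $Z$. The Gaussian form of the same inequalities then gives
$$\widetilde\E\|Z\|^p\eqsim\|\phi\|_{\gamma(H,X)}^p+\|\psi\|_{\gamma(H,\gamma(H,X))}^p.$$
The result now follows from Theorem \ref{thm:cont}.
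\end{proof}

\begin{rem}
It follows that $I$ extends to an isomorphism from the closure of the elementary pairs in $L^p(\Om;\gamma(H,X)\oplus\gamma(H,\gamma(H,X)))$ onto a closed subspace of $L^p(\Om;C([0,1]^2;X))$. For $p\le2$ this subspace is the closure of the square integrable martingales which vanish on the axes. This follows from the Wong--Zakai theorem, Doob's inequality, and the density of $L^2(\Om)\ot X$ in $L^2(\Om;X)$.
\end{rem}

\end{document}
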